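\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newenvironment{items}{\begin{enumerate}[label=(\roman*),itemsep=2pt]}{\end{enumerate}}

\newcommand{\MM}{\mathfrak M}
\newcommand{\NN}{\mathfrak N}
\newcommand{\RR}{\mathfrak R}
\newcommand{\Sf}{\mathfrak S}
\newcommand{\sR}{\mathsf R}
\newcommand{\sL}{\mathsf L}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\aaa}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Var}{\mathrm{Var}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
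\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\soc}{soc}

\title{Absence of Poles in the Motivic Hall Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in the motivic Hall algebra of an exact or triangulated
category, conjugation by the class of a subcategory closed under sums
and summands creates no poles at any root of unity. We use this to
settle the absence of poles conjecture of Kontsevich and Soibelman for
Hall algebras: it holds if and only if a Brauer obstruction vanishes.
We also prove their conjecture for Calabi--Yau categories of dimension
three whose charge lattice is generated by objects, and for all charge
lattices in the $\ell$-adic realization. The main tool is a
Grothendieck group of algebroids without unit, in which the fixed
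points of cyclotomic inertia are exactly the classes of varieties.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

We work over a field $k$ of characteristic zero, and write $q$ for the
class of the affine line.

Let $\MM$ be the stack of objects of a $k$-linear category which is
either exact or triangulated. (The axioms are in
Section~\ref{sec-hall}.) The cases to keep in mind are
\begin{items}
\item coherent sheaves on a projective variety, and representations of
a quiver with relations,
\item the derived category of a smooth projective variety, and more
generally the ind-constructible triangulated categories of Kontsevich
and Soibelman \cite{KS}.
\end{items}

\subsubsection*{Regular elements}

The motivic Hall algebra $H(\MM)$ is spanned by stacks over $\MM$.
Their stabilizers put the polynomials $q^n-1$ into denominators. We
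call an element \emph{regular} if it lies in the subalgebra $H_+(\MM)$
spanned over $\zz[q^{\pm1}]$ by \emph{varieties} over $\MM$. Thus no
denominator other than $q$ is allowed.

Donaldson--Thomas invariants are extracted from series $g=[\NN]$ in a
completion $\hat H(\MM)$. Here $\NN\subset\MM$ is a substack closed
under direct sums and summands, for instance the semistable objects of
one slope. With the necessary finiteness conditions, we call such an
$\NN$ \emph{admissible}. For an additive function $\lambda$ on $\NN$,
we also consider the series $g^\lambda$, in which an object $M$ has
weight $q^{\lambda(M)}$.

Joyce's no-poles theorem \cite{Joyce} says that $\log g$ has at most a
simple pole at $q=1$. Behrend and Ronagh \cite{BR} explained this
through the spectrum of the inertia operator. Kontsevich and Soibelman
\cite[Section~7.3]{KS} predicted something stronger: quotients such as
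$g^\lambda*g^{-1}$ should have no poles at \emph{any} root of unity.

\subsubsection*{Example}

For vector spaces we have $g=\sum_n[B\GL_n]$. The degree two part of
$(q-1)\log g$ is
$$(q-1)\Big(1-\frac{q+1}2\Big)[B\GL_2]
=-\frac1{2q(q+1)}\,[\Spec k\to B\GL_2]\,,$$
which has a pole at $q=-1$. On the other hand
$$g^{\dim}*g^{-1}=1+[\Spec k\to B\GL_1]\,,$$
because a vector is either zero, or spans a line with a chosen basis.
This argument needs a fibre functor and a notion of cyclic object. In
general we have neither.

A second calculation shows what we do instead. Let $A$ be the algebra
of $2\times2$ matrices with vanishing second row. It has no unit. The
invertible elements of $1+A$ form the group
$G=\mathbb G_a\rtimes\Gm$. The non-zero idempotents of $A$ form an
affine line, on which $G$ acts transitively with stabilizer $\Gm$. Let
$\Psi_m$ be the operator which adds to each point of a stack a
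homomorphism from $\mu_{m+1}$ to its stabilizer. Then
$$\Psi_m[BG]=[BG]+m\,[B\Gm]\,,\qquad \Psi_m[B\Gm]=(m+1)[B\Gm]\,.$$
So $[BG]-[B\Gm]$ is fixed by every $\Psi_m$. It is also regular.
Indeed, $B\Gm\to BG$ is a torsor under a line bundle whose total space
is $BG\sqcup B\mathbb G_a$. If we identify the class of a torsor with
the class of its vector bundle, we get
$$[BG]-[B\Gm]=-[B\mathbb G_a]=-q^{-1}\,.$$
We will see that this is a general phenomenon.

\subsubsection*{Results}

We call $\lambda$ \emph{realizable} if it is the rank of a virtual
module over the universal endomorphism algebra
(Definition~\ref{def-real}). The basic example is
$\lambda=\chi(E,\,\cdot\,)$, for an object $E$.

\begin{introthm}[Absence of poles]\label{thm1}
Let $\MM$ be exact or triangulated, and let $\NN\subset\MM$ be
admissible, with class $g$.
\begin{items}
\item The map $x\mapsto g*x*g^{-1}$ is an automorphism of
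$\hat H_+(\MM)$.
\item If $\lambda$ is realizable, then
$g^\lambda*g^{-1}\in\hat H_+(\MM)$.
\end{items}
\end{introthm}

There is no hypothesis on homological dimension, and no moduli space
is required to exist.

Section~7.3 of \cite{KS} contains two conjectures. One of them is
about the Hall algebra. It takes for $\NN$ a heart of finite length
whose simple objects form a constructible set, and for $\lambda$ the
length, and it asserts that $g^\lambda*g^{-1}$ is regular. We determine
when this is true.

\begin{introthm}[The Hall algebra conjecture]\label{thm2}
Let $\NN$ be an admissible length category, and $\lambda$ the length.
Then $g^\lambda*g^{-1}$ is regular if and only if the $\Gm$-gerbe of
simple objects of $\NN$ is trivial over the pieces of some
stratification.
\end{introthm}

So the conjecture holds whenever the simple objects have piecewise
universal families. It fails, for example, for modules of finite
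length over an Azumaya algebra on a complex surface which is
non-trivial at the generic point.

The other conjecture \cite[Conjecture~8]{KS} is about the motivic
Donaldson--Thomas series $A_\Sigma^{\rm mot}$ of a strict sector
$\Sigma$. This series lies in a quantum torus with generators
$\hat e_\gamma$, indexed by the charge lattice $\Gamma$. Let $D_+$ be
the subring of coefficients in which only $q^{1/2}$ is inverted.

\begin{introthm}[The Calabi--Yau conjecture]\label{thm3}
Consider an ind-constructible Calabi--Yau category of dimension three
with stability structure and orientation data, and with the
integration homomorphism of \cite{KS}. The series
$$A_\Sigma^{\rm mot}\,\hat e_\gamma\,(A_\Sigma^{\rm mot})^{-1}$$
has coefficients in $D_+$, for every $\gamma$ in the subgroup of
$\Gamma$ generated by classes of objects defined over $k$. In the
$\ell$-adic realization, over a finitely generated field, it has no
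poles for any $\gamma\in\Gamma$.
\end{introthm}

In particular, the conjecture holds in full if $k$ is algebraically
closed and $\Gamma$ is the numerical Grothendieck group.

These theorems come from a statement about inertia. For an algebroid
$X$, we define a Grothendieck group $B(X)$ of algebroids over $X$,
whose algebras need not have a unit. Apart from scissor relations, we
only identify certain torsors with their vector bundles. Write
$K_+(X)=K(\Var/X)[q^{-1}]$.

\begin{introthm}[Fixed points of inertia]\label{thm4}
The map $K_+(X)\to B(X)$ is split injective. Its image consists of the
elements fixed by all the operators $\Psi_m$.
\end{introthm}

Theorem~\ref{thm1} follows from this, because $g$ is group-like for the
coproduct underlying the $\Psi_m$. Moreover, we never divide by
$q^n-1$. An identity in $H_+(\MM)$ only gives an identity in
$K_+(\MM)$ up to classes killed by a product of such polynomials, but
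the injectivity in Theorem~\ref{thm4} removes this ambiguity.

\begin{introthm}[Wall-crossing without denominators]\label{thm5}
Let $\MM$ be exact.
\begin{items}
\item Conjugation by $[\NN]$ lifts to a canonical automorphism
$\Ad_\NN$ of the Hall algebra $\hat K_+(\MM)$. If $(\NN',\NN'')$ is a
torsion pair in $\NN$, then $\Ad_\NN=\Ad_{\NN'}\Ad_{\NN''}$.
\item If $\MM$ is hereditary and $k$ is algebraically closed, the
$\Ad_\NN$ descend to automorphisms of the quantum torus with
coefficients in $K(\Var)[q^{-1}]$, satisfying the same relations.
Their specializations at $q=1$ are Poisson automorphisms over
$K(\Var)/(q-1)$.
\end{items}
\end{introthm}

\subsubsection*{Discussion}

The theorem of Joyce, its treatment in \cite{BR}, and its extension to
non-linear stacks by Bu, Ib\'a\~nez N\'u\~nez and Kinjo \cite{BIK},
all concern the point $q=1$. Bridgeland
\cite[Section~6.3]{BridgelandCurves} deduced from Joyce's theorem a
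version of Theorem~\ref{thm1}(i) for abelian categories. That version
requires the classes of all projective spaces to be inverted, as in
\cite[Section~5]{BridgelandScattering}, so it gives no information at
the other roots of unity.

For modules over an algebra, framed moduli spaces give formulas like
the one in our first example, see \cite{ER,Mozgovoy}. The
cohomological integrality theorems \cite{KSCoHA,DM,BDIKP} imply, in
their settings, the Hodge realization of Theorem~\ref{thm3}. They also
give the integrality of BPS invariants, which we do not address. They
do not yield statements in the Hall algebra itself, or in the
Grothendieck ring.

The operators $\Psi_m$ are linear combinations of idempotent operators
like those of \cite{BR}, and these go back to Joyce's virtual
projections. For algebras with unit, the part of virtual rank zero is
visibly spanned by spaces. Without a unit it is not, as our second
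example shows, and Theorem~\ref{thm4} is what replaces this
observation. It may be viewed as a motivic relative of Brown's
divisibility theorem for Euler characteristics \cite{Brown}. Behrend
and Ronagh asked for a coproduct on the Hall algebra, and for a Poisson
lift of their integral to $K(\Var)/(q-1)$. Our coproduct takes values
in $B(\MM\times\MM)$, and not in a tensor square.
Theorem~\ref{thm5} provides Poisson lifts for regular elements and for
the wall-crossing automorphisms.

One case of \cite[Conjecture~8]{KS} remains open. If $\gamma$ is not in
the subgroup generated by objects, we prove only the $\ell$-adic
statement, whereas the conjecture is formulated in a finer ring of
equivalence classes of motives.

\section{Algebroids without unit}

\subsection{Constructible stacks}

A \emph{stack} is a countable disjoint union of reduced algebraic
stacks of finite type over $k$, with affine stabilizers. We always work
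up to stratification. Thus substacks are constructible, and morphisms
and vector bundles are only given on the pieces of a stratification.
Kernels and cokernels of bundle maps are computed fibrewise. As
$k$ has characteristic zero, a morphism which is an equivalence on
$K$-points, for all algebraically closed fields $K\supset k$, is an
isomorphism in this sense (compare \cite[Section~3]{BridgelandIntro}).

A stack of finite type can be stratified by quotients $Y/\GL_n$ of
varieties \cite[Proposition~3.5.9]{Kresch}. It can also be stratified
by gerbes over varieties, which gives it a \emph{coarse space}. A
vector bundle on which inertia acts trivially descends to the coarse
space, and so is piecewise trivial.

Let $H(X)$ be the Grothendieck group of finite type stacks over $X$,
modulo the relation that a vector bundle of rank $n$ over $Y$ has the
class of $\aaa^n\times Y$. We recall from
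\cite{Ekedahl,BridgelandIntro} that $H(X)$ is the localization of
$K_+(X)=K(\Var/X)[q^{-1}]$ at all $q^n-1$. In $H(X)$, a torsor under a
vector bundle has the class of the bundle. We write $H_+(X)$ for the
image of $K_+(X)$.

\subsection{Algebroids, bimodules and torsors}

Let $A$ be a bundle of associative algebras, not necessarily with unit.
Let $A^+=\mathcal O\oplus A$ be obtained by adjoining a unit, and let
$G(A)$ be the group of invertible elements of $1+A\subset A^+$.

\begin{defn}
An \textbf{algebroid} is a stack $X$ with a bundle of algebras $A=A_X$
and an isomorphism of the inertia stack $I_X$ with $G(A)$. A
\textbf{morphism} of algebroids is a morphism of stacks together with a
homomorphism of algebras which induces the given map on inertia. The
\textbf{rank} of $X$ is the maximal rank of $A$.
\end{defn}

If $A$ has a unit, then $G(A)\cong A^\times$, and we recover the strict
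algebroids of \cite{BR}. Since $G(A)$ is dense in $1+A$, inertia acts
on $A$ by conjugation. Fibered products of algebroids are formed by
taking fibered products of stacks and of algebras. A variety is an
algebroid with $A=0$.

We say that $X$ is \emph{nilpotent} if all fibres of $A$ are nilpotent.
We say that $X$ \emph{has a central idempotent} if $A$ has a central
idempotent section which vanishes nowhere.

\begin{defn}
A \textbf{bimodule} on $X$ is a vector bundle $V$ with the structure of
a unital $A^+$-bimodule, such that $\sigma\in G(A)$ acts by
$v\mapsto\sigma v\sigma^{-1}$. A $V$-torsor $P\to X$ is \textbf{linear}
if for every geometric point $p$ of $P$ there is a linear map
$\delta_p:A^+\to V$, with $\delta_p(1)=0$, such that
$$\sigma\cdot p=p+\delta_p(\sigma)\sigma^{-1}\qquad
\text{for all $\sigma\in G(A)$.}$$
\end{defn}

By density of $G(A)$, the map $\delta_p$ is unique and is a derivation.
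It satisfies $\delta_{p+v}(a)=\delta_p(a)+av-va$. The stack $P$ is an
algebroid, whose algebra at $p$ is $A\cap\ker\delta_p$. In particular,
the total space of $V$ is an algebroid, whose algebra at $v$ is the
commutant of $v$. Bimodules and linear torsors can be pulled back along
morphisms of algebroids.

\subsection{The Grothendieck group}

\begin{defn}
For an algebroid $X$, let $B(X)$ be the $\zz[q^{\pm1}]$-module
generated by morphisms of algebroids $Y\to X$, with $Y$ of finite type.
The relations are the scissor relations, $[\aaa^1\times Y]=q[Y]$, and
the \textbf{torsor relations} $[P]=[V]$, for every linear $V$-torsor
$P$ over $Y$.
\end{defn}

These groups have pushforwards, pullbacks along morphisms of finite
type, and external products $\boxtimes$. If $X$ is of finite type,
$B(X)$ is a commutative ring under fibered product. There are natural
maps
$$K_+(X)\longrightarrow B(X)\longrightarrow H(X)\,.$$
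We do \emph{not} impose $[V]=q^{\rk V}[Y]$ in $B(X)$.

\subsubsection*{Nilpotent algebroids}

\begin{lem}\label{nil}
To every nilpotent algebroid $Y$ of finite type one can attach a class
$|Y|\in K_+(Y)$, additive under stratifications, such that
\begin{items}
\item $[Z]=q^n|Y|$, if $Z\to Y$ is a variety whose fibres over all
field-valued points are isomorphic to $\aaa^n$,
\item $|P|=q^n|Y|$, if $P\to Y$ is a linear torsor under a bimodule of
rank $n$,
\item the image of $|Y|$ in $B(Y)$ is $[Y]$.
\end{items}
\end{lem}

\begin{proof}
A gerbe with unipotent stabilizers over a field of characteristic zero
is neutral. (Rigidify by the centre, use induction, and note that
vector groups have no $H^2$.) After stratifying, we may therefore
assume that $Y=B_ZG(A)$ for a variety $Z$, with $A$ of constant rank
$n$. The fibres of $Z\to Y$ are isomorphic to $\aaa^n$, and we set
$|Y|=q^{-n}[Z]$.

Suppose that $Z'\to Y$ is any variety with fibres $\aaa^{n'}$. Then
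$Z\times_YZ'$ is a piecewise trivial affine fibration over both $Z$ and
$Z'$. This proves (i), and shows that $|Y|$ is well defined. For (ii),
apply (i) to $Z\times_YP\to P$.

For (iii), consider the powers $A^i$ of $A$. The morphism
$B_ZG(A^{i+1})\to B_ZG(A^i)$ is a linear torsor under $A^i/A^{i+1}$, on
which $A^i$ acts by zero. This bundle is piecewise trivial. The torsor
relations therefore give $[Z]=q^n[Y]$.
\end{proof}

\subsubsection*{Principal idempotents}

Let $Y$ be an algebroid of finite type. Let $J\subset A$ be the
radical, which is the kernel of the trace form of $A^+$, and let $u$ be
the unit of the semi-simple algebra $A/J$. Thus $u$ vanishes exactly on
the nilpotent locus $Y^{\rm nil}$. Define bimodules
$$T_i=u\,(J^i/J^{i+1})\,(1-u)\,\oplus\,(1-u)\,(J^i/J^{i+1})\,u\,,
\qquad T_Y=\bigoplus_{i\geq1}T_i\,.$$
Let $T_Y^\circ$ be the complement of the zero section in $T_Y$.

Let $Q_i\to Y$ be the stack of idempotents of $A/J^i$ which lift $u$.
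Then $Q_1=Y$. An idempotent of $A/J^i$ lifts to an idempotent $e$ of
$A/J^{i+1}$. Another lift $e+t$ is idempotent if and only if
$et+te=t$, that is, if $t\in T_i$. Hence $Q_{i+1}\to Q_i$ is a linear
$T_i$-torsor, with $\delta_e(a)=ae-ea$. We write $Q_Y=Q_i$, for
$i\gg0$.

\begin{lem}\label{principal}
\begin{items}
\item At every point of $T_Y^\circ$, the algebra is a proper subalgebra
of $A$. The same holds at every point of $Q_Y$ over which $T_Y\neq0$.
\item Over $Y\setminus Y^{\rm nil}$, the algebroid $Q_Y$ has a central
idempotent.
\item $B(X)$ is spanned by nilpotent algebroids and by algebroids with
a central idempotent.
\end{items}
\end{lem}

\begin{proof}
A lift $e$ of $u$ commutes with no non-zero element of $T_Y$. The
algebra of $Q_Y$ at $e$ is $eAe\oplus(1-e)A(1-e)$. It has codimension
$\rk T_Y$ in $A$, and $e$ is central in it. This proves (i) and (ii).
The torsor relations give $[Q_Y]=[T_Y]=[Y]+[T_Y^\circ]$, and (iii)
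follows by induction on the rank.
\end{proof}

\subsubsection*{Powers of $q$}

For a bimodule $V$ on an algebroid $X$ of finite type, write
$q^V\in B(X)$ for the class of its total space. Its image in $H(X)$ is
$q^{\rk V}$.

\begin{lem}\label{powers}
The class $q^V$ is a unit, and is multiplicative in short exact
sequences. Hence it is defined for virtual bimodules. It depends only
on the numbers $\rk(eVe')$, where $e,e'$ run over the idempotents of
$A^+$ at the geometric points of $X$.
\end{lem}

\begin{proof}
For an exact sequence $0\to V'\to V\to V''\to0$, the morphism
$V\to V''$ is a linear $V'$-torsor. This gives multiplicativity.

Let $Y\to X$ have algebra of constant rank. The elements of $V|_Y$
which commute with all of $A_Y$ form a piecewise trivial bundle. We may
assume that it has constant rank $s$. Its complement in $V|_Y$ is an
algebroid of smaller rank than $Y$. So $q^V[Y]$ equals $q^s[Y]$ plus
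terms of smaller rank. By induction, multiplication by $q^V$ is
surjective, and $q^V$ is a unit.

For the last claim, it suffices to compare two actual bimodules. By
passing to the associated graded of the radical filtration, we may
assume that both are fibrewise semi-simple. If the ranks agree, the two
bimodules are isomorphic at every geometric point. Inertia acts
trivially on the bundle of bimodule homomorphisms between them. So this
bundle descends to the coarse space, and a general section over the
generic point of a stratum is an isomorphism.
\end{proof}

If $X$ is not of finite type, multiplication by $q^V$ is still defined
on $B(X)$.

\section{The fixed points of inertia}

\subsection{The retraction onto varieties}

\begin{thm}\label{retraction}
There is a unique $\zz[q^{\pm1}]$-linear map $r:B(X)\to K_+(X)$ such
that $r[Y]=|Y|$ if $Y$ is nilpotent, and $r[Y]=0$ if $Y$ has a central
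idempotent. It is $K(\Var)$-linear, and commutes with pushforward.
\end{thm}

\begin{proof}
Uniqueness follows from Lemma~\ref{principal}(iii). We define $r(Y)$ by
induction on the rank, by $r(Y)=|Y^{\rm nil}|-r(T_Y^\circ)$.
Equivalently,
\begin{equation}\label{defr}
r(T_Y)=|Y^{\rm nil}|\,.
\end{equation}
This is compatible with stratifications, with products with varieties,
and with pushforward. It has the required value on nilpotent
algebroids. A central idempotent of $Y$ commutes with every element of
$T_Y$, so it is also a central idempotent of $T_Y^\circ$. By induction,
$r$ vanishes on algebroids with a central idempotent.

It remains to prove that $r(P)=r(V)$, for every linear $V$-torsor $P$
over $Y$. We use induction on the rank $n$ of $Y$. The induction
hypothesis applies to the pullback of any linear torsor to any
algebroid of rank less than $n$. We may assume that $A$, $J$ and
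$T=T_Y$ have constant rank. All products below are over $Y$.

\emph{Case 1: $Y$ is nilpotent.} This is Lemma~\ref{nil}(ii).

\emph{Case 2: $Y$ is not nilpotent, and $T=0$.} Then $Q_Y=Y$, so $Y$
has a central idempotent $c$. Write $V=V_0\oplus V_1$, where $V_0$ is
the commutant of $c$, and $V_1=cV(1-c)\oplus(1-c)Vc$. From $c^2=c$ we
get $\delta_p(c)\in V_1$. The map $v\mapsto cv-vc$ is bijective on
$V_1$. Hence $P_0=\{p\mid\delta_p(c)=0\}$ is a linear $V_0$-torsor, and
$$P=P_0\times V_1\,,\qquad V=V_0\times V_1$$
as algebroids. The complement of the zero section of $V_1$ has rank
less than $n$, so over it the two sides have the same image under $r$.
Over the zero section we get $P_0$ and $V_0$. Both have the central
idempotent $c$, so $r$ vanishes on both.

\emph{Case 3: $T\neq0$.} Write $Q=Q_Y$. We claim that for $Y'=P$, and
for $Y'=V$,
\begin{equation}\label{swap}
r(Y'\times T)=r(Y'\times Q)\,.
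\end{equation}
The algebra of $Y'$ is a subalgebra of $A$, and we treat separately the
two loci where it is, or is not, equal to $A$. On the locus where it is
smaller, all the algebroids
$Y'\times Q_i\times T_{i+1}\times T_{i+2}\times\cdots$ have rank less
than $n$. The induction hypothesis lets us replace $T_i$ by the torsor
$Q_{i+1}\to Q_i$, for one $i$ after the other, and (\ref{swap})
follows. On the locus where the algebra equals $A$, we have
$Y'\times T=T_{Y'}$, so the left side vanishes by (\ref{defr}). The
right side vanishes because $Y'\times Q$ has a central idempotent. This
proves the claim.

By Lemma~\ref{principal}(i), both $T^\circ$ and $Q$ have rank less than
$n$. Using the induction hypothesis over $T^\circ$, then (\ref{swap}),
and then the induction hypothesis over $Q$, we get
\begin{align*}
r(P)-r(V)&=r(P\times T)-r(V\times T)\\
&=r(P\times Q)-r(V\times Q)=0\,.\qedhere
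\end{align*}
\end{proof}

The map $r$ is left inverse to $K_+(X)\to B(X)$. From now on we regard
$K_+(X)$ as a submodule of $B(X)$.

\subsection{The operators $\Psi_m$}

For $m\geq0$, let $Y^{[m]}\to Y$ be the stack of $m$-tuples
$(e_1,\ldots,e_m)$ of orthogonal idempotents in $A$, which are allowed
to vanish. It is an algebroid, whose algebra is the commutant of the
$e_i$. We put $e_0=1-\sum e_i\in A^+$. Such a tuple is the same thing
as a homomorphism $\mu_{m+1}\to G(A)$, so $Y^{[m]}$ is a cyclotomic
inertia stack.

The construction $Y\mapsto Y^{[m]}$ is functorial, and commutes with
fibered products. It takes the total space of a bimodule $V$ to the
total space of
$$V^{[m]}=\bigoplus_{i=0}^me_iVe_i\,.$$
It takes a linear $V$-torsor to a linear $V^{[m]}$-torsor, because
every derivation of the \'etale algebra spanned by $e_0,\ldots,e_m$ is
inner. So it defines a map
$$\Delta_m:B(X)\longrightarrow B(X^{[m]})\,,$$
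which is compatible with pushforward, pullback and products, and
satisfies $\Delta_m(q^Vz)=q^{V^{[m]}}\Delta_mz$. We define the operator
$\Psi_m$ on $B(X)$ to be $\Delta_m$, followed by pushforward to $X$.

\begin{proof}[Proof of Theorem~\ref{thm4}]
We have seen that $r$ is a retraction. Clearly $\Psi_m$ fixes the class
of every nilpotent algebroid, and in particular fixes $K_+(X)$.

Let $E_nY$ be the stack of $n$-tuples of \emph{non-zero} orthogonal
idempotents. It is empty for large $n$, and
$$\Psi_m[Y]=\sum_n\binom mn[E_nY]\,.$$
So for every $z\in B(X)$, the iterated differences of the function
$m\mapsto\Psi_mz$ eventually vanish. This function has a unique
extension to all $m\in\zz$ with the same property. In this way we get a
linear operator $\Psi_{-1}$.

Suppose that $Y$ has a central idempotent $c$. A point of $Y^{[m]}$
then consists of a decomposition $c=ce_0+\ldots+ce_m$ into $m+1$
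orthogonal idempotents, together with $m$ orthogonal idempotents in
$(1-c)A$. Sorting by which of these vanish, we get
$$\Psi_m[Y]=\sum_{j\geq1,\ l\geq0}\binom{m+1}j\binom ml[Y_{j,l}]\,,$$
with algebroids $Y_{j,l}$ which do not depend on $m$. The term $j=0$ is
missing because $c\neq0$. Hence $\Psi_{-1}[Y]=0$. For nilpotent $Y$ we
have $\Psi_{-1}[Y]=[Y]=|Y|$. By Lemma~\ref{principal}(iii), we conclude
that $\Psi_{-1}=r$.

If now $\Psi_mz=z$ for all $m\geq0$, then
$z=\Psi_{-1}z=r(z)\in K_+(X)$.
\end{proof}

\section{Absence of poles}

\subsection{The Hall algebra}\label{sec-hall}

A \emph{linear stack} is a stack $\MM$ with a vector bundle $\Hom$ on
$\MM\times\MM$ and a composition law. For every algebraically closed
$K\supset k$, the groupoid $\MM(K)$ must consist of the objects and
isomorphisms of an idempotent complete additive $K$-linear category.
The direct sum, with its projectors, must be given by a morphism of
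stacks. Then $(\MM,\End)$ is an algebroid, and $\Hom$ is a bimodule on
$\MM\times\MM$. Splitting idempotents gives an isomorphism of
algebroids
$$\MM^{[m]}=\MM^{m+1}\,,\qquad
(M,e_1,\ldots,e_m)\longmapsto(e_0M,\ldots,e_mM)\,,$$
under which the projection to $\MM$ becomes the direct sum. So
$\Delta_m$ is an iterated coproduct $B(\MM)\to B(\MM^{m+1})$.

We assume that the categories $\MM(K)$ are all exact, or all
triangulated, compatibly with field extensions. The conflations, or the
distinguished triangles,
\begin{equation}\label{triangle}
E\xrightarrow{\ \phi\ }M\xrightarrow{\ \psi\ }F\
\big(\xrightarrow{\ \alpha\ }E[1]\big)
\end{equation}
are required to form a substack $\MM^{(2)}$ of the stack of all
diagrams of this shape. Let $a:\MM^{(2)}\to\MM\times\MM$ be given by
$(E,F)$, and $b:\MM^{(2)}\to\MM$ by $M$. We require $a$ to be of finite
type. In the triangulated case the shift must be an automorphism of the
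linear stack, and $\Ext^i$ must vanish for $i\ll0$ on every substack of
finite type. In the exact case we put $\Ext^i=0$ for $i<0$. We write
$$(E,F)_{<0}=\sum_{i<0}(-1)^i\dim\Ext^i(E,F)\,,$$
and define $(E,F)_{\leq0}$ similarly.

These conditions cover the exact linear algebraic stacks of \cite{BR},
and the idempotent complete ind-constructible categories of
\cite[Section~3]{KS}. Idempotent completeness is automatic in the
presence of a bounded $t$-structure \cite{LeChen}.

In the exact case, the Hall product on $H(\MM)$ is
$x*y=b_*a^*(x\boxtimes y)$. In the triangulated case it is defined in
\cite[Section~6.1]{KS} as follows. Let $X$ and $Y$ be varieties,
carrying families $E$ and $F$. Let $W_n$ be the total space of
$\Ext^1(F,E)$ over the locus in $X\times Y$ where $(F,E)_{\leq0}=n$,
mapped to $\MM$ by the cone of $F[-1]\to E$. Then
\begin{equation}\label{KSproduct}
[X]*[Y]=\sum_nq^{-n}[W_n]\,.
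\end{equation}
In both cases the product is associative, and $H_+(\MM)$ is a
subalgebra.

\subsubsection*{Admissible substacks}

We fix a decomposition $\MM=\coprod_{\gamma\in\Gamma}\MM_\gamma$,
indexed by an abelian group and additive on (\ref{triangle}). We also
fix a homomorphism $h:\Gamma\to\mathbb R$, the \emph{height}. A hat
denotes the group of formal sums over $\Gamma$ with only finitely many
terms in each half space $h\leq c$. On $\MM^{m+1}$ we use the total
class.

\begin{defn}
A substack $\NN\subset\MM$ is \textbf{admissible} if
\begin{items}
\item it contains $0$, and is closed under direct sums and direct
summands,
\item $h>0$ on its non-zero objects, and $\NN\cap\{h\leq c\}$ is of
finite type for all $c$,
\item $\Ext^i(F,F)=0$ for $F\in\NN$ and $i<0$.
\end{items}
\end{defn}

We write $g=[\NN]$, both in $\hat B(\MM)$ and in $\hat H(\MM)$. By (ii)
it is invertible in $\hat H(\MM)$. By (i) it is group-like:
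$$\Delta_mg=g^{\boxtimes(m+1)}\,.$$

\begin{defn}\label{def-real}
An integer valued function $\lambda$ on the geometric points of $\NN$
is \textbf{realizable} if there is a virtual left $\End$-module $W$ on
$\NN$ such that $\rk(eW_M)=\lambda(eM)$, for every geometric point $M$
and every idempotent $e\in\End(M)$.
\end{defn}

We regard $W$ as a bimodule on which $\End$ acts by zero on the right.
The realizable functions form a group.

\begin{ex}\label{euler}
Let $\MM$ be triangulated, with only finitely many non-zero $\Ext^i$ on
each substack of finite type. If $E$ is an object defined over $k$,
then $\chi(E,\,\cdot\,)$ is realized by
$W_M=\sum(-1)^i\Ext^i(E,M)$.
\end{ex}

\subsection{Multiplication by $g$}

Cones are not functorial, so (\ref{KSproduct}) does not directly define
a product on $B(\MM)$. But we only need to multiply by $g$, and this
can be done without choosing cones.

Let $\RR$ be the stack of morphisms $\phi:E\to M$ which occur in a
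diagram (\ref{triangle}) with $F\in\NN$. It is a substack of the total
space of $\Hom$, and hence an algebroid. Let $s,t:\RR\to\MM$ be given
by $E$ and $M$. The part of $\RR$ where $h(F)\leq c$ is of finite type
over $\MM$, via $s$. On $\RR$ we have the virtual bimodule
$$U=\sum_{i<0}(-1)^i\big(\Ext^i(E,M)-\Ext^i(M,M)\big)\,.$$
We define an operator on $\hat B(\MM)$ by
$$\sR z=t_*(q^Us^*z)\,.$$
The same construction in the opposite category defines an operator
$\sL$. It uses the morphisms $\psi:M\to F$ with $E\in\NN$.

\begin{lem}\label{operators}
\begin{items}
\item $\sR$ is invertible, and $\sR(1)=\sL(1)=g$.
\item Let $\sR_m$ be the operator defined by
$\NN^{m+1}\subset\MM^{m+1}$. Then $\Delta_m\sR=\sR_m\Delta_m$, and
$\sR_m(z_0\boxtimes\ldots\boxtimes z_m)=
\sR z_0\boxtimes\ldots\boxtimes\sR z_m$. The same holds for $\sL$.
\item In $\hat H(\MM)$ we have $\sR z=z*g$ and $\sL z=g*z$.
\end{items}
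\end{lem}

\begin{proof}
The part of $\RR$ where $F=0$ contributes the identity to $\sR$, and
the rest raises the height. Where $E=0$, we have $M\in\NN$ and $U=0$.
This proves (i).

A point of $\RR^{[m]}$ is a morphism $\phi$ with a decomposition
$\phi=\phi_0\oplus\ldots\oplus\phi_m$. The cone of $\phi$ is the sum of
the cones of the $\phi_i$. In the exact case, $\phi$ is an inflation if
and only if all the $\phi_i$ are, and the cokernels add up, because the
category is idempotent complete \cite{Buhler}. As $\NN$ is closed under
sums and summands, $\RR^{[m]}=\RR^{m+1}$. Moreover, $U^{[m]}$ is the
sum of the $m+1$ copies of $U$. This proves (ii).

In the exact case, (iii) is the definition of the product. In the
triangulated case it is a form of To\"en's formula
\cite{Toen,XiaoXu}, and we give the proof for $\sR$. For a triangle
(\ref{triangle}), put
\begin{align*}
N_M&=\{f\in\End M\mid f\phi=0,\ \psi f=0\}\,,\\
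N_F&=\{f\in\End F\mid f\psi=0,\ \alpha f=0\}\,.
\end{align*}
Both algebras have square zero. The completions of a given $\alpha$ to
a distinguished triangle form a gerbe with group $1+N_M$. Those of a
given $\phi$ form a gerbe with group $1+N_F$. In $H$, passing to a
gerbe under a vector group of dimension $n$ multiplies a class by
$q^{-n}$: after passing to a $\GL_N$-torsor the base is a variety, and
the gerbe is piecewise neutral. So (\ref{KSproduct}) says that
$$x*y=b_*\big(q^{\dim N_M-(F,E)_{\leq0}}\,a^*(x\boxtimes y)\big)\,,$$
first for varieties, and then by linearity for all $x,y$. Taking $y=g$,
we are reduced to proving that
\begin{equation}\label{exponent}
\dim N_M-\dim N_F-(F,E)_{\leq0}=(E,M)_{<0}-(M,M)_{<0}+(F,F)_{<0}\,,
\end{equation}
since the last term vanishes for $F\in\NN$.

Consider the maps $\psi^*:\Hom(F,M)\to\End M$ and
$\psi_*:\Hom(F,M)\to\End F$. The subspace $\{f\mid\psi f\psi=0\}$
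contains the kernels of both. Its images are $N_M$ and $N_F$. Hence
$$\dim N_M-\dim N_F=\dim\ker\psi_*-\dim\ker\psi^*\,.$$
The long exact sequences for $\Hom(F,\,\cdot\,)$ and
$\Hom(\,\cdot\,,M)$ give
\begin{align*}
\dim\ker\psi_*&=(F,E)_{\leq0}+(F,F)_{<0}-(F,M)_{<0}\,,\\
\dim\ker\psi^*&=-(E,M)_{<0}+(M,M)_{<0}-(F,M)_{<0}\,.
\end{align*}
Subtracting, we get (\ref{exponent}).
\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{key}
Suppose that $y\in\hat B(\MM)$ satisfies
$\Delta_my=y\boxtimes g^{\boxtimes m}$, for all $m$. Then
$\sR^{-1}y\in\hat K_+(\MM)$.
\end{prop}

\begin{proof}
Put $z=\sR^{-1}y$. By Lemma~\ref{operators},
$$\sR_m\Delta_mz=\Delta_my=\sR z\boxtimes\sR(1)^{\boxtimes m}
=\sR_m(z\boxtimes1^{\boxtimes m})\,.$$
As $\sR_m$ is invertible, $\Delta_mz=z\boxtimes1^{\boxtimes m}$.
Pushing forward by the direct sum gives $\Psi_mz=z$. Now apply
Theorem~\ref{thm4} in each degree.
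\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For $x\in\hat K_+(\MM)$ we have
$\Delta_mx=x\boxtimes1^{\boxtimes m}$. Hence $y=\sL x$ satisfies the
hypothesis of Proposition~\ref{key}. The image of $\sR^{-1}\sL x$ in
$\hat H(\MM)$ is $g*x*g^{-1}$, which is therefore regular. Conjugation
by $g$ is the identity plus terms which raise the height, so its
inverse also preserves $\hat H_+(\MM)$. This proves (i).

For (ii), let $W$ realize $\lambda$, and put $y=q^Wg$. The image of $y$
in $\hat H(\MM)$ is $g^\lambda$. As $We_i=0$ for $i\geq1$, we have
$W^{[m]}=e_0W$. On $\NN^{m+1}$, the virtual modules
$e_0W_{M_0\oplus\ldots\oplus M_m}$ and $W_{M_0}$ have the same ranks
on all idempotents. By Lemma~\ref{powers},
$\Delta_my=y\boxtimes g^{\boxtimes m}$. So Proposition~\ref{key}
applies again.
\end{proof}

\section{The conjectures of Kontsevich and Soibelman}

\subsection{Length categories}

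We call an admissible $\NN$ a \emph{length category} if every $\NN(K)$
is an abelian category of finite length, closed under extensions in
$\MM(K)$, whose short exact sequences are the diagrams
(\ref{triangle}) with all terms in $\NN$. The simple objects then form
a substack $\Sf$, which is a $\Gm$-gerbe over its coarse space. A
vector bundle on $\Sf$ has \emph{weight one} if $\Gm$ acts on it by
scalar multiplication. The gerbe is piecewise trivial if and only if
it carries a line bundle of weight one.

\begin{prop}\label{socle}
Let $\NN$ be a length category, and let $\lambda$ be additive on short
exact sequences. Suppose that $\lambda|_\Sf$ is the rank of a virtual
bundle $V$ of weight one. Then $\lambda$ is realizable.
\end{prop}

\begin{proof}
Let $Z$ be the coarse space of $\Sf$. The virtual bundle
$\Hom(S,M)\otimes V_S$ on $\Sf\times\NN$ descends to $Z\times\NN$. Its
support is quasi-finite over $\NN$, and hence piecewise finite \'etale.
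Pushing forward, we get a virtual left module
$$W'_M=\bigoplus_S\Hom(S,M)\otimes V_S\,,
\qquad\rk(eW'_M)=\lambda(\soc eM)\,.$$

The short exact sequences $E\to M\to F$ with $E=\soc M$ form a substack
of $\MM^{(2)}$. Indeed, they are singled out by the equality of three
constructible functions, namely the lengths of $E$, of $\soc E$ and of
$\soc M$. This substack maps isomorphically to $\NN$, because the socle
is functorial. So $\kappa(M)=M/\soc M$ is a morphism of algebroids
$\NN\to\NN$. The sum $W=\sum_{j\geq0}(\kappa^j)^*W'$ is finite on every
substack of finite type, and realizes $\lambda$.
\end{proof}

\subsection{The Brauer obstruction}

The invariant in the next proof is in the spirit of those of Ekedahl
\cite{Ekedahl}.

\begin{lem}\label{brauer}
Let $\mathcal G$ be a non-trivial $\Gm$-gerbe over a field $K$ of
characteristic zero. Then $(q-1)[\mathcal G]\notin H_+(\Spec K)$.
\end{lem}

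\begin{proof}
Let $X$ be smooth and projective over $K$. Consider the group of
$i$-cycles on $X_{\bar K}$ modulo numerical equivalence, and its
subgroup of Galois invariants. Let $c_i(X)$ be the index, in this
subgroup, of the classes of cycles defined over $K$. It is finite, by a
norm argument. It depends only on the integral Chow motive of $X$, and
is multiplicative in direct sums of motives. So the polynomial
$$\mu(X)=\sum_i\log c_i(X)\,q^i$$
satisfies the blow-up relation, and
$\mu(\mathbb P^1\times X)=(1+q)\mu(X)$. By Bittner's presentation of
the Grothendieck group \cite{Bittner}, it extends to a
$\zz[q^{\pm1}]$-linear map $K_+(\Spec K)\to\mathbb R[q^{\pm1}]$, and
then to a linear map $H(\Spec K)\to\mathbb R(q)$.

Choose a vector bundle of weight one on $\mathcal G$, say of rank $n$.
The complement of its zero section is a Severi--Brauer variety $P$ of
dimension $n-1$, and $[P]=(q^n-1)[\mathcal G]$. Hence
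$$\mu\big((q-1)[\mathcal G]\big)=\frac{\mu(P)}{1+q+\ldots+q^{n-1}}\,.$$
We have $c_{n-1}(P)=1$, whereas $c_0(P)>1$ is the index of the Brauer
class. So $\mu(P)$ is a non-zero polynomial of degree less than $n-1$,
and the quotient is not a Laurent polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If $\Sf$ is piecewise trivial, the length is realizable by
Proposition~\ref{socle}, and Theorem~\ref{thm1}(ii) applies.

Conversely, the restriction of $g^\lambda*g^{-1}$ to $\Sf$ is
$(q-1)[\Sf]$. Suppose that it is regular. Push it forward to the coarse
space, and restrict to a point. By Lemma~\ref{brauer}, the gerbe is
trivial over the residue field of every point. By noetherian induction,
it is piecewise trivial.
\end{proof}

\begin{rmk}
If $\Sf$ is of finite type, it carries a bundle of weight one of some
constant rank $N>0$. Hence $g^{N\lambda}*g^{-1}$ is always regular, for
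this $N$.
\end{rmk}

\begin{rmk}
The class $(q-1)[\mathcal G]$ is the class of the inertia stack of
$\mathcal G$. So over a field with non-trivial Brauer group, the class
of an inertia stack need not come from $K(\Var)[q^{-1}]$. This confirms,
for such fields, a suspicion expressed in the introduction of
\cite{BR}.
\end{rmk}

\subsubsection*{The $\ell$-adic realization}

The obstruction disappears in cohomology. Let $k$ be finitely generated
over $\qq$. For a variety $Z$, let $K_\ell(Z)$ be the Grothendieck
group of constructible $\qq_\ell$-sheaves, on which $q$ acts by
tensoring with $\qq_\ell(-1)$. Direct image with compact supports gives
a map $H(Z)\to K_\ell(Z)\otimes_{\zz[q^{\pm1}]}\qq(q)$.

\begin{prop}\label{ladic}
Let $\NN$ be a length category with coarse space $\pi:\NN\to Z$, and
let $\lambda$ be any constructible function which is additive on short
exact sequences. In every degree, the realization of
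$\pi_*(g^\lambda*g^{-1})$ lies in the image of $K_\ell(Z)$.
\end{prop}

\begin{proof}
By noetherian induction and spreading out, it suffices to prove this at
each point $z$ of $Z$. Let $K$ be its residue field. The group
$K_\ell(\Spec K)$ is free abelian on the irreducible representations of
$\Gal(\bar K/K)$. The Tate twist permutes these freely, because the
cyclotomic character has infinite order.

The composition factors of the object defined by $z$ form a finite
\'etale $K$-scheme $C$, which carries a $\Gm$-gerbe pulled back from
$\Sf$. Choose a Severi--Brauer scheme over $C$ for this gerbe, and let
$K'$ be the function field of its Weil restriction to $K$. Then the
gerbe splits over $C_{K'}$.

Let $\NN'\subset\NN_{K'}$ be the length category of objects whose
composition factors lie in $C_{K'}$. By Proposition~\ref{socle},
$\lambda$ is realizable on $\NN'$. The restriction of
$g^\lambda*g^{-1}$ to $z$ only involves subquotients of the object $z$.
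So after extension to $K'$ it can be computed in $\NN'$, and it is
regular by Theorem~\ref{thm1}(ii).

The Weil restriction is geometrically integral, so the Galois group of
$K'$ surjects onto that of $K$. Therefore $K_\ell(\Spec K)$ is a direct
summand of the free $\zz[q^{\pm1}]$-module $K_\ell(\Spec K')$. An
element which has no poles over $K'$ has none over $K$.
\end{proof}

\subsection{Calabi--Yau categories}

We now take the setting of \cite[Section~6]{KS}. The lattice $\Gamma$
carries a skew form $\langle\,,\rangle$ extending the Euler form. Let
$\Sigma$ be a strict sector. The objects whose Harder--Narasimhan
factors have phase in $\Sigma$ form an admissible substack $\NN$, where
$h$ is a real linear function of the central charge which is positive
on $\Sigma$. If $\Sigma$ is a ray, $\NN$ is a length category.

The integration map $\Phi$ takes values in the quantum torus with
relations
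$\hat e_\gamma\hat e_\beta=q^{\langle\gamma,\beta\rangle/2}
\hat e_{\gamma+\beta}$, and $A_\Sigma^{\rm mot}=\Phi(g)$. We use only
two properties of $\Phi$.
\begin{items}
\item It is a homomorphism of graded algebras \cite[Section~6.3]{KS}.
(In the motivic case this rests on the integral identity, for which see
\cite{Le}.)
\item It takes a variety $Y\to\MM_\gamma$ to $\hat e_\gamma$ times the
integral over $Y$ of a weight function $w$ on $\MM$. This integral lies
in $D_+$.
\end{items}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Put $\lambda=\langle\,\cdot\,,\gamma\rangle$. The relations of the
quantum torus give
$$\hat e_\gamma^{-1}\,A_\Sigma^{\rm mot}\,\hat e_\gamma\,
(A_\Sigma^{\rm mot})^{-1}=\Phi(g^\lambda*g^{-1})\,.$$
If $\gamma$ lies in the subgroup generated by objects, then $\lambda$
is realizable by Example~\ref{euler}. By Theorem~\ref{thm1}(ii) and
property (ii), the right side has coefficients in $D_+$.

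Now consider the $\ell$-adic realization, and any $\gamma$. The series
$A_\Sigma^{\rm mot}$ is an ordered product over the rays in $\Sigma$,
so we may assume that $\Sigma$ is a ray. The weight $w$ is a virtual
constructible sheaf with monodromy. As all stabilizers are connected,
$w$ is the pullback of a virtual sheaf $w_0$ on the coarse space $Z$.
By the projection formula, $\Phi(g^\lambda*g^{-1})$ is the integral
over $Z$ of $\pi_*(g^\lambda*g^{-1})\otimes w_0$. It has no poles, by
Proposition~\ref{ladic}.
\end{proof}

\section{Wall-crossing without denominators}

\subsection{The exact case}

Let $\MM$ be exact. Then $\MM^{(2)}$ is an algebroid, whose algebra
consists of the endomorphisms of the conflation, and $a$ and $b$ are
morphisms of algebroids. So the formula $x*y=b_*a^*(x\boxtimes y)$
defines a product on $B(\MM)$. It is associative, because the usual
isomorphism between the two stacks of filtrations of length three
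respects endomorphisms. As in Lemma~\ref{operators}, we have
$(\MM^{(2)})^{[m]}=(\MM^{(2)})^{m+1}$. Hence
$\Delta_m:B(\MM)\to B(\MM^{m+1})$ is an algebra homomorphism.

A pair of admissible substacks $(\NN',\NN'')$ is a \emph{torsion pair}
in $\NN$ if $b$ maps $a^{-1}(\NN'\times\NN'')$ isomorphically onto
$\NN$. Harder--Narasimhan filtrations provide examples.

\begin{proof}[Proof of Theorem~\ref{thm5}(i)]
The product of two varieties is a nilpotent algebroid, with algebra
$\Hom(F,E)$. So $K_+(\MM)$ is a subalgebra of $B(\MM)$. We define
$\Ad_\NN$ to be conjugation by $g$ in $\hat B(\MM)$. It equals
$\sR^{-1}\sL$, and so it preserves $\hat K_+(\MM)$, by
Proposition~\ref{key}. Its restriction is invertible, being the
identity plus terms which raise the height. For a torsion pair we have
$[\NN]=[\NN']*[\NN'']$ in $\hat B(\MM)$.
\end{proof}

\subsection{The hereditary case}

Assume that $k$ is algebraically closed, and that $\MM$ is
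\emph{hereditary}. By this we mean that $\Ext^1$ is a bimodule on
$\MM\times\MM$, that the extension class is a morphism from $\MM^{(2)}$
to its total space, and that the rank of the virtual bimodule
$\HH=\Hom-\Ext^1$ is given by a bilinear form $\chi$ on $\Gamma$.

Let $\TT$ be the free $K(\Var)[q^{-1}]$-module on symbols $u^\gamma$,
where $\gamma$ runs over the classes of objects. We give it the product
and the bracket
$$u^\gamma*u^\beta=q^{-\chi(\beta,\gamma)}u^{\gamma+\beta}\,,\qquad
\{u^\gamma,u^\beta\}=
\frac{q^{-\chi(\beta,\gamma)}-q^{-\chi(\gamma,\beta)}}{q-1}\,
u^{\gamma+\beta}\,.$$
At $q=1$ we get a Poisson algebra over $K(\Var)/(q-1)$. Define
$$\int:B(\MM)\longrightarrow\TT\,,\qquad
\int z=\sum_\gamma r(z_\gamma)\,u^\gamma\,,$$
where $z_\gamma$ is pushed forward to $\Spec k$. We use the same
convention for $r$ in the rest of this section.

\subsubsection*{The integral of a product}

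\begin{lem}\label{sqzero}
Let $f:Y'\to Y$ be a morphism of algebroids of finite type which is
bijective on geometric points and surjective on algebras. Suppose that
the kernel has square zero, and is the pullback of a bimodule $I$ on
$Y$. Then $r(f^*\eta)=r(q^{-I}\eta)$, for all $\eta\in B(Y)$.
\end{lem}

\begin{proof}
We prove the equivalent formula $r(q^If^*\eta)=r(\eta)$. The hypothesis
is stable under base change. So by Lemma~\ref{principal}(iii), we may
assume that $\eta=[Y]$, and that $Y$ is nilpotent or has a central
idempotent.

In the first case, $Y'$ and $Y$ are unipotent gerbes over the same
coarse space. Hence $|Y'|=q^{-\rk I}|Y|$, and the claim follows from
Lemma~\ref{nil}(ii).

In the second case, let $c$ be the central idempotent, and write
$I=I_0\oplus I_1$ as in Case~2 of Theorem~\ref{retraction}. The lifts
of $c$ to idempotents of $A_{Y'}$ form a linear $I_1$-torsor $P$ over
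$Y'$. So $q^I[Y']=[I_0\times_YP]$. This algebroid has a central
idempotent, namely the lift of $c$. Thus both sides vanish.
\end{proof}

\begin{prop}\label{product}
Let $Y_i\to\MM_{\gamma_i}$ be algebroids of finite type, carrying
families $M_i$, and put $\gamma=\sum\gamma_i$. Then
$$\int[Y_1]*\ldots*[Y_n]=
r\big(q^{-\sum_{i<j}\HH(M_j,M_i)}[Y_1\times\ldots\times Y_n]\big)\,
u^\gamma\,.$$
In particular, $\int:K_+(\MM)\to\TT$ is a surjective algebra
homomorphism.
\end{prop}

\begin{proof}
The morphism from $\MM^{(2)}$ to the total space of $\Ext^1(F,E)$
satisfies the hypothesis of Lemma~\ref{sqzero}, with $I=\Hom(F,E)$. So
for every $Y\to\MM\times\MM$ and every $\eta\in B(Y)$, we have
$$r(a^*\eta)=r(q^{-\HH(F,E)}\eta)\,.$$
Next, consider a conflation $E\to M\to F$ and a further object $N$. The
virtual bimodules $\HH(N,M)$ and $\HH(N,E)+\HH(N,F)$ have the same
ranks on all idempotents, because $\chi$ is bilinear. By
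Lemma~\ref{powers}, they define the same power of $q$. Using these two
facts alternately, we remove the Hall products one at a time, starting
with the last.
\end{proof}

\subsubsection*{The wall-crossing automorphisms}

\begin{proof}[Proof of Theorem~\ref{thm5}(ii)]
Let $X\to\MM_\gamma$ be a variety, carrying a family $E$. Expand
$$\Ad_\NN[X]=\sum_{n\geq0}(-1)^n\,g*[X]*(g-1)^{*n}\,,$$
and apply Proposition~\ref{product} to each term. As $A_X=0$, every
idempotent acts on $E$ by $0$ or $1$. So the ranks in
Lemma~\ref{powers} do not change if we replace $E$ by a constant family
$E_\gamma$ of the same class. After this replacement, $X$ splits off as
a factor. Hence
$$\int\Ad_\NN[X]=[X]\int\Ad_\NN[E_\gamma]\,.$$
It follows that $\Ad_\NN$ descends, along the surjection $\int$, to an
endomorphism $\Theta_\NN$ of $\hat\TT$. It is an algebra automorphism,
and the relations of part (i) pass to the $\Theta_\NN$.

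It remains to show that $\Theta_\NN$ preserves the bracket. This is not
formal, because we may not divide by $q-1$. For an algebroid $Y$ over
$\MM$, let $Y^+$ be $Y\times B\Gm$, with algebra $A_Y^+$, where the new
unit acts on objects as the identity. This construction preserves
linear torsors, so it defines an operator $z\mapsto z^+$ on $B(\MM)$.
It commutes with $\sL$ and $\sR$, and hence with $\Ad_\NN$.

Let $x,y\in K_+(\MM)$. The element $x^+$ is primitive:
$$\Delta_mx^+=\sum_{i=0}^m
1^{\boxtimes i}\boxtimes x^+\boxtimes1^{\boxtimes(m-i)}\,.$$
As $\Delta_m$ is multiplicative, the commutator $[x^+,y]$ is fixed by
all $\Psi_m$, and so it lies in $K_+(\MM)$.

If $L$ is a line bundle of weight $\pm1$ on $B\Gm$, then
$q^L[B\Gm]=[B\Gm]+[\Spec k]$. Hence
$$r\big(q^{nL}[B\Gm]\big)=\frac{q^n-1}{q-1}\qquad
\text{for all $n\in\zz$.}$$
With Proposition~\ref{product} and Lemma~\ref{powers}, this gives
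$$\int[x^+,y]=\Big\{\int x,\int y\Big\}\,.$$
Now integrate the identity
$\Ad_\NN[x^+,y]=[(\Ad_\NN x)^+,\Ad_\NN y]$. We find that $\Theta_\NN$
preserves the bracket on $\hat\TT$. So its specialization at $q=1$ is a
Poisson automorphism.
\end{proof}

\end{document}
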